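# Non-Hamiltonian circle actions with isolated fixed points from a singular quintic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, explicit proof of Tolman's theorem that some closed connected symplectic six-manifold carries a non-Hamiltonian symplectic circle action with exactly 32 fixed points. The manifold is built from one quintic polynomial, and the symplectic form is given by one formula. The same construction realizes every positive even number of fixed points. In particular it gives an action with exactly two fixed points, which answers a question of Jang and Tolman.

## 1. Introduction

A symplectic circle action on $(M,\eta)$ with generating vector field $\xi$ is *Hamiltonian* if the closed form $\iota_\xi\eta$ is exact. On a closed connected manifold, an action with a fixed point is Hamiltonian in the Kähler case (Frankel [Fr]) and in dimension four (McDuff [Mc]). McDuff also constructed a non-Hamiltonian action in dimension six whose fixed set is a union of tori. McDuff and Salamon [MS] asked whether the fixed set of a non-Hamiltonian action can be finite and non-empty.

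**Previous results.** Tolman [T, Theorem 1] answered this by constructing a non-Hamiltonian symplectic circle action with exactly 32 fixed points on a closed connected six-manifold. Jang and Tolman [JT] obtained $2k$ fixed points for every $k\ge5$, and asked whether two fixed points are possible.

These are the only earlier constructions known to us. Both glue together several Hamiltonian pieces. The gluing maps come from a classification of tame K3 surfaces up to symplectomorphism, which rests on the Torelli theorem, the surjectivity of the period map, and lattice theory. The fixed points are created by the cutting and blow-up theory of Tolman and Watts [TW].

**What is new.** We prove the following.

> **Theorem.** For every integer $k\ge1$ there is a closed, connected, six-dimensional symplectic manifold with a non-Hamiltonian symplectic circle action that has exactly $2k$ fixed points. Of these, $k$ have weights $\{1,2,-3\}$ and $k$ have weights $\{-1,-2,3\}$.

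The case $k=16$ gives Tolman's theorem, and the cases $k\geq 5$ give that of Jang and Tolman. To our knowledge the cases $k\le 4$ are new. Our examples differ from the earlier ones, as the weights show: those in [T] are $\pm\{1,1,-2\}$.

The proof uses only linear algebra and calculus with differential forms. It needs no theory of K3 surfaces, orbifolds, symplectic cuts, blow-ups or Moser arguments, and no result from the papers above.

**The idea.** We start from a quintic threefold with a Hamiltonian circle action. Its only singular points are the minimum and the maximum of the moment map. We cut off these two ends and join copies of what remains into a ring, reversing the sign of the Kähler form $\omega$ from one copy to the next. The sign can be reversed without losing nondegeneracy because a quintic has a holomorphic volume form $\Theta$, and $\operatorname{Re}(\iota_\xi\Theta)+c\,\omega$ is nondegenerate transverse to the complexified orbits for *every* real $c$.

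Closing up Hamiltonian pieces into a ring goes back to [Mc]. Passing a Kähler form through zero with the help of a holomorphic two-form, and relating the two signs by complex conjugation, are ideas from [T, §4], where they are applied to a flat torus. A related modification of a symplectic end by a closed two-form appears in [Mi]. The gain here is that the quintic already contains the fixed points, and the gluing maps are the identity or an explicit involution.

## 2. The quintic

Let $S^1\subset\mathbb C^*$ act on $\mathbb{CP}^4$ by $x_j\mapsto\lambda^{w_j}x_j$, where
$$(w_0,w_1,w_2,w_3,w_4)=(-4,-1,0,1,4).$$
Let $\xi$ generate the action of $\lambda=e^{it}$. The fixed points are the coordinate points $p_j=[e_j]$. The polynomial
$$F=x_0x_3^4+x_1^4x_4+x_2^5+x_0^2x_2x_4^2$$
is invariant, so the circle acts on
$$Y=\{F=0\}\smallsetminus\{p_0,p_4\}\subset\mathbb{CP}^4 .$$

**Lemma 1.** *$Y$ is a smooth complex threefold, and its fixed points are $p_1$ and $p_3$.*

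*Proof.* The partial derivatives of $F$ are
$$F_0=x_3^4+2x_0x_2x_4^2,\qquad F_1=4x_1^3x_4,\qquad F_2=5x_2^4+x_0^2x_4^2,$$
$$F_3=4x_0x_3^3,\qquad F_4=x_1^4+2x_0^2x_2x_4 .$$
Suppose they all vanish. From $F_3=0$ and $x_0F_0=0$ we get $x_0x_2x_4=0$. Then $F_0=F_4=x_2F_2=0$ gives $x_3=x_1=x_2=0$, and $F_2=0$ gives $x_0x_4=0$. So the point is $p_0$ or $p_4$. Finally, $F$ vanishes at $p_1$ and $p_3$ but not at $p_2$. ∎

### The Kähler form and its primitives

On the chart $\{x_m\neq0\}$ put $z_j=x_j/x_m$ for $0\le j\le 4$, and
$$\beta_m=\frac{\sum_j\operatorname{Im}(\bar z_j\,dz_j)}{\sum_j|z_j|^2}.$$
This one-form is invariant, and $d\beta_m=i\partial\bar\partial\log\sum_j|z_j|^2$ is the Fubini–Study form $\omega$. Since $z_j$ has weight $w_j-w_m$,
$$\beta_m(\xi)=\mu-w_m,\qquad\text{where}\quad \mu=\frac{\sum_j w_j|x_j|^2}{\sum_j|x_j|^2}.$$
Cartan's formula gives $\iota_\xi\omega=-d\mu$.

From now on we restrict everything to $Y$. There $\omega$ is a Kähler form, so the critical points of $\mu$ are $p_1$ and $p_3$, with values $-1$ and $1$. The set $Y\cap\{|\mu|\le2\}$ is compact, because the deleted points $p_0,p_4$ have $|\mu|=4$.

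If $\mu<-1$ then $x_0\ne0$, and if $\mu>1$ then $x_4\neq0$. So we can define an invariant one-form $\beta$ on $\{|\mu|>1\}$ by taking $\beta_0$ on $\{\mu<-1\}$ and $\beta_4$ on $\{\mu>1\}$. It satisfies
$$d\beta=\omega,\qquad \beta(\xi)=\mu-4\operatorname{sgn}\mu. \tag{1}$$

### A second closed two-form

We recall the classical holomorphic volume form of a quintic. At $y=[x]\in Y$ we have $T_yY=\ker dF_x/\mathbb Cx$. Choose $n\in\mathbb C^5$ with $dF_x(n)\ne0$, and for $v_1,v_2,v_3\in\ker dF_x$ set
$$\Theta(v_1,v_2,v_3)=\frac{\det(n,x,v_1,v_2,v_3)}{dF_x(n)}. \tag{2}$$
The numerator is linear in $n$ and vanishes for $n\in\ker dF_x$, so the quotient does not depend on $n$. It depends on the $v_i$ only modulo $x$. Multiplying $x,v_1,v_2,v_3$ by a scalar $c$ multiplies both numerator and denominator by $c^4$. Thus $\Theta$ is a well-defined holomorphic three-form on $Y$.

The form $\Theta$ is nowhere zero, since the determinant is nonzero when the $v_i$ represent a basis of $T_yY$. It is closed, being holomorphic of top degree. By (2) it is preserved by every matrix of determinant one that preserves $F$. As $\sum w_j=0$, it is $S^1$-invariant. Put
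$$\sigma=\operatorname{Re}(\iota_\xi\Theta).$$
This two-form is invariant, and it is closed by Cartan's formula. It satisfies $\iota_\xi\sigma=0$ and vanishes at the fixed points.

At a point $y\in Y$ that is not fixed, let $V_y\subset T_yY$ be the Hermitian orthogonal complement of $\xi$. This is a complex two-plane, and since $d\mu=-\iota_\xi\omega$,
$$\ker d\mu_y=\mathbb R\xi\oplus V_y. \tag{3}$$

**Lemma 2.** *For every $c\in\mathbb R$, the form $\sigma+c\,\omega$ is nondegenerate on $V_y$.*

*Proof.* Choose complex linear coordinates $u_1,u_2$ on $V_y$ in which $\omega=\frac i2\sum du_j\wedge d\bar u_j$. Then $\sigma=\operatorname{Re}(a\,du_1\wedge du_2)$ on $V_y$, and $a\ne0$ because $\Theta$ is nonzero on $T_yY=\mathbb C\xi\oplus V_y$. On $V_y$ we therefore have $\sigma\wedge\omega=0$ and $\sigma^2=|a|^2\omega^2$. Hence
$$(\sigma+c\,\omega)^2=(|a|^2+c^2)\,\omega^2\ne0. \qquad ∎$$

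### An involution

Let $\tau[x_0:x_1:x_2:x_3:x_4]=[\bar x_4:\bar x_3:\bar x_2:\bar x_1:\bar x_0]$.

**Lemma 3.** *The map $\tau$ preserves $Y$, commutes with the circle action, and satisfies*
$$\tau^*\mu=-\mu,\qquad\tau^*\beta=-\beta,\qquad\tau^*\omega=-\omega,\qquad\tau^*\sigma=\sigma .$$

*Proof.* Reversing the five coordinates has determinant one and preserves $F$, and $F$ has real coefficients. So $\tau$ preserves $Y$, and $\tau^*\Theta=\overline\Theta$ by (2). Since $w_{4-j}=-w_j$, the map $\tau$ commutes with the action and negates $\mu$. In particular it preserves $\xi$, so $\tau^*\sigma=\sigma$. The formula for $\beta_m$ gives $\tau^*\beta_m=-\beta_{4-m}$, which proves the other two identities. ∎

## 3. Proof of the Theorem

### Step 1. A noncompact manifold

Let
$$N=\{(y,\theta)\in Y\times\mathbb R:\ \mu(y)=2\cos\theta\},$$
with the circle acting on the first factor. The differential $d\mu+2\sin\theta\,d\theta$ of the defining equation is nonzero at each point of $N$, because $d\mu=0$ forces $|\mu|=1$ while $\sin\theta=0$ forces $|\mu|=2$. So $N$ is a smooth six-manifold.

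Its fixed points are the points $(p_3,\theta)$ with $\cos\theta=\frac12$ and $(p_1,\theta)$ with $\cos\theta=-\frac12$. There is exactly one for each $\theta\equiv\pm\pi/3 \pmod\pi$.

### Step 2. A closed invariant two-form

Choose a smooth, odd, nondecreasing function $\chi\colon\mathbb R\to\mathbb R$ with $\chi'(0)>0$ and $\chi(u)=1$ for $u\ge\frac12$. Put $s=\chi(\sin\theta)$. Pull the forms of §2 back to $N$, keeping their names, and define
$$\boxed{\ \eta=\sigma+s\,\omega+ds\wedge\beta.\ }$$
On the support of $ds$ we have $|\sin\theta|\le\frac12$, so $|\mu|\ge\sqrt3>1$ and $\beta$ is defined. The last term therefore extends smoothly by zero to all of $N$. The form $\eta$ is invariant, and by (1)
$$d\eta=ds\wedge\omega-ds\wedge d\beta=0 .$$

Using $\iota_\xi\sigma=0$, equation (1), and $\mu=2\cos\theta$, we find
$$\iota_\xi\eta=-s\,d\mu-\beta(\xi)\,ds=g(\theta)\,d\theta, \tag{4}$$
where
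$$g(\theta)=2\sin\theta\;\chi(\sin\theta)+\big(4-2|\cos\theta|\big)\,|\cos\theta|\;\chi'(\sin\theta).$$
Both summands are nonnegative. The first is positive when $\sin\theta\ne0$, and the second is positive when $\sin\theta=0$. Hence $g>0$ everywhere.

### Step 3. The form is nondegenerate

At a fixed point $(y,\theta)$ we have $d\mu=0$ and $|\sin\theta|=\sqrt3/2$. So the tangent space of $N$ is $T_yY\times0$, and $s=\pm1$, $ds=0$ and $\sigma=0$ there. Thus $\eta=\pm\omega$ at this point, and this is nondegenerate.

At any other point $d\mu_y\ne0$. So $d\theta$ is nonzero on the tangent space of $N$, and by (3) its kernel there is
$$\ker d\mu_y\times 0=\mathbb R\xi\oplus V_y .$$
Let $v$ be a tangent vector with $\iota_v\eta=0$. By (4), $g\,d\theta(v)=\eta(\xi,v)=0$. Hence $v=b\xi+v'$ with $b\in\mathbb R$ and $v'\in V_y$.

Both $\iota_\xi\eta$ and $ds$ are multiples of $d\theta$, so they vanish on $V_y$. For every $u\in V_y$ we therefore get
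$$0=\eta(v,u)=(\sigma+s\,\omega)(v',u).$$
Lemma 2 gives $v'=0$. Then $0=\iota_v\eta=b\,g\,d\theta$ gives $b=0$. So $\eta$ is symplectic.

### Step 4. Compact connected quotients

Define $T\colon N\to N$ by
$$T(y,\theta)=(\tau y,\ \theta+\pi).$$
By Lemma 3 this is an equivariant diffeomorphism. It preserves $\sigma$ and negates each of $s$, $\omega$ and $\beta$. So it preserves $\eta$.

All the fixed points lie in one component of $N$. Indeed, $F$ vanishes on the coordinate lines $p_ap_b$ for $(a,b)=(0,1),(1,3),(3,4)$. For these pairs the formula
$$\gamma(t)=\big[\sqrt{w_b-t}\;e_a+\sqrt{t-w_a}\;e_b\big],\qquad w_a\le t\le w_b,$$
defines a continuous path $\gamma\colon(-4,4)\to Y$ with $\mu(\gamma(t))=t$, $\gamma(-1)=p_1$ and $\gamma(1)=p_3$. The path $\theta\mapsto(\gamma(2\cos\theta),\theta)$ in $N$ passes through every fixed point.

Let $N_0$ be the component containing this path. It is preserved by the circle. It is also preserved by $T$, since $T$ permutes the fixed points. As $T$ translates $\theta$ by $\pi$, the group it generates acts freely and properly. Therefore
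$$M_k=N_0/\langle T^k\rangle$$
is a connected symplectic six-manifold with a symplectic circle action. It is compact, because it is the image of $N_0\cap\{0\le\theta\le k\pi\}$, a closed subset of the compact set $(Y\cap\{|\mu|\le2\})\times[0,k\pi]$.

### Step 5. The fixed points

The fixed points of $M_k$ are the zeros of $\xi$, so they correspond to the fixed points of $N$ with $0\le\theta<k\pi$. By Step 1 there are exactly $2k$ of them. They are the images of $(p_3,\pi/3)$ and $(p_1,2\pi/3)$ under $T^j$ for $0\le j<k$.

At these two points $\eta=\omega$, so the weights are those of $T_{p_3}Y$ and $T_{p_1}Y$. At $p_1$ we have $dF=dx_4$, so the weights are $w_j-w_1$ for $j=0,2,3$, namely $-3,1,2$. At $p_3$ we have $dF=dx_0$, so the weights are $w_j-w_3$ for $j=1,2,4$, namely $-2,-1,3$. The equivariant symplectomorphism $T$ preserves weights.

### Step 6. The action is not Hamiltonian

Suppose that $\iota_\xi\eta=dH$ on $M_k$, and lift $H$ to a $T^k$-invariant function on $N_0$. Since $N_0$ is connected, (4) shows that $H=G(\theta)$ for some primitive $G$ of $g$. But $g>0$, so $G(\theta+k\pi)>G(\theta)$. This contradicts $T^k$-invariance and completes the proof. ∎

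## 4. Consequences

**The possible numbers of fixed points in dimension six.** If a symplectic circle action on a closed six-manifold has finitely many fixed points, then their number is even [PT]. So a positive integer is the number of fixed points of a non-Hamiltonian symplectic circle action on a closed connected six-manifold if and only if it is even.

**Higher dimensions.** As in [T], let $n\ge3$ and take the diagonal action on $M_k\times\mathbb{CP}^{n-3}$, where the circle acts linearly with distinct weights on the second factor. This action has exactly $2k(n-2)$ fixed points. It is not Hamiltonian, because its restriction to $M_k\times\{\text{a fixed point}\}$ is not. The case $k=16$ is the corollary to Theorem 1 in [T].
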